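\documentclass[10pt]{llncs}
\usepackage{amssymb,amsmath}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\dep}{\mathrm{depth}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Algorithms for Exact Centerpoints\\ in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A centerpoint of $n$ points in $\Rd$ can be found in $O(n\log\log n)$ expected
time for every fixed $d$. Our algorithm is randomized, needs no general
position assumption, and returns an exact centerpoint with probability at least
$1-1/n$. For $d\geq 3$ the best previous bound was $O(n^{d-1})$.
Suppose that the largest Tukey depth is $n/(d+1)+k$. Then a point whose depth is
within $k^{\rho}$ of the largest, for a constant $\rho<1$, can be found in
$O(n(\log\log n)^2)$ expected time, and a deepest point can be found in
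$O(n\log^2(k+\log n)+k^{O(1)})$ expected time.
\end{abstract}

\section{Introduction}
Centerpoints and Tukey medians are two generalizations of the median to a set
$P$ of $n$ points in $\Rd$. The \emph{depth} of a point $x\in\Rd$ is the
smallest number of points of $P$ in a closed halfspace that contains $x$. A
\emph{Tukey median} is a point of largest depth. A \emph{centerpoint} is any
point of depth at least $n/(d+1)$. Rado~\cite{R46} proved that a centerpoint
always exists, and the fraction $1/(d+1)$ is best possible. In the plane a
centerpoint can be found in linear time~\cite{JM94}. In three or more dimensions
the fastest known way to find one has been to compute a Tukey median, which
takes $O(n^{d-1})$ expected time~\cite{C04,CHJ22}. That bound is believed to be
essentially optimal for medians because of their connection with affine
degeneracy testing. To our knowledge it has been open whether centerpoints are
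easier, and even whether one can be found in subquadratic time in
$\mathbb{R}^3$.

\emph{Approximate centerpoints} are much cheaper. A point of depth
$n/(d+1)-\eps n$ can be found in linear time for fixed $d$ and
$\eps$~\cite{CEMST96,M95a}, and weaker guarantees are attainable in time
polynomial in $d$~\cite{CEMST96,HJ19,Ch24}. The errors of these methods are
proportional to $n$. We measure the error against a different quantity. If the
largest depth is $n/(d+1)+k$, we call $k$ the \emph{excess} of $P$. A point
whose depth is within $k$ of the largest is an exact centerpoint. It is
therefore enough to approximate the Tukey median with an additive error that
scales with $k$, and we show that this takes almost linear time.
\\
{\bf Centerpoints.} Cole, Sharir, and Yap~\cite{CSY87} gave algorithms with
running times $n\log^{O(1)}n$ in the plane and $n^2\log^{O(1)}n$ in
$\mathbb{R}^3$; see also Naor and Sharir~\cite{NS90}. Jadhav and
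Mukhopadhyay~\cite{JM94} reduced the planar bound to $O(n)$. Chan~\cite{C04}
obtained $O(n^{d-1})$ expected time for all $d\geq3$. Our main result removes
the dimension from the exponent.
\begin{itemize}
\item For every fixed $d$, an exact centerpoint can be found in
$O(n\log\log n)$ expected time with probability at least $1-1/n$.
\end{itemize}
This is within a factor $O(\log\log n)$ of optimal. Unlike the exact algorithms
cited above, ours is a Monte Carlo algorithm: it does not certify its output. We
leave open whether the time can be made linear and whether a deterministic
algorithm can match it. The algorithm is given in section~\ref{sec:center}.
\\
{\bf Tukey Medians.} The $O(n^{d-1})$ bound does not improve when the excess is
small. We give two results that depend on the excess $k$, which need not be
known in advance. They are proved in section~\ref{sec:median}.
\begin{itemize}
\item The largest depth can be attained up to an additive term $k^{\rho}$ in
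$O(n(\log\log n)^2)$ expected time, where $\rho<1$ depends only on $d$.
\item A Tukey median can be found in $O(n\log^2(k+\log n)+k^{O(1)})$ expected
time.
\end{itemize}
{\bf Techniques.} We follow the scheme that Nekrich~\cite{N09} used to count the
$k$ points in an orthogonal range with additive error $k^{\rho}$. There, a
sequence of approximate boundaries determines $k$ up to a constant factor and
isolates $O(k)$ relevant points. An estimator whose error is a power of its
input size is then applied to those points only. We use simplices in place of
boundaries. A simplex which shows that the excess is at most $t$ splits almost
all of $P$ into $d+1$ clusters, and every halfspace that matters differs from
one of the clusters in $O(t)$ points (section~\ref{sec:simplex}). We count the
clusters exactly and estimate only the differences, so the error is $t^{\rho}$
rather than $n^{\rho}$. Each estimate yields the next simplex. Once $t$ is
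small, the same structure leads to a fast exact algorithm
(section~\ref{sec:exact}).

Several other ideas are borrowed. Covering the space with $d+1$ halfspaces is a
classical way to bound the largest depth~\cite{DG92}. Magazinov and
P\'or~\cite{MP18}, in their work on centerlines, showed that a measure whose
largest depth is close to $1/(d+1)$ splits into $d+1$ cones in an essentially
unique way. Lemmas~\ref{lem:cone} and~\ref{lem:rigid} are discrete statements of
this kind. We prove them because we need errors linear in $t$ and allow
degenerate inputs. The exact algorithm rests on Chan's technique for implicit
linear programs~\cite{C04}; what is new is a fast violation test. Our use of
sampling is in the spirit of~\cite{AH08,HS11}.

We work in the real RAM model with constant-time random sampling. Hidden
constants depend on $d$, and $n$ is assumed to exceed a suitable constant. Point
sets may contain repeated points. An event holds \emph{with high probability}
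(w.h.p.) if it fails with probability at most $n^{-c}$, where $c$ is a constant
that we are free to choose.

\section{Simplices of Small Load}
\label{sec:simplex}
In this section we describe the structure of point sets with small excess. A
\emph{function} always means an affine function on $\Rd$. For a finite point set
$Q$ and a function $\phi$, let $Q(\phi)=\{p\in Q:\phi(p)>0\}$. The \emph{weight}
of $\phi$ is $w_Q(\phi)=|Q(\phi)|$, and we set $\mu_Q=|Q|/(d+1)$. We drop the
subscript when the set is clear. A closed halfspace can be enlarged slightly to
an open one without gaining points, so
\[
\dep_Q(x)=\min\{w_Q(\phi):\phi(x)>0\}.
\]

A finite family of functions is a \emph{cover} if at every point of $\Rd$ at
least one of them is positive. No depth exceeds the largest weight in a cover.
Let $S$ be a closed $d$-dimensional simplex with vertices $v_0,\ldots,v_d$. Its
\emph{coordinates} are the barycentric coordinate functions
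$\psi_0,\ldots,\psi_d$. They sum to $1$ and hence form a cover. The \emph{load}
of $S$ is $\load_Q(S)=\max_i w_Q(\psi_i)$, and its \emph{slack} is
$\load_Q(S)-\mu_Q$. Thus the slack of any simplex is at least the excess of $Q$,
which is nonnegative.

\begin{lemma}\label{lem:cover}
If every function in a cover has weight less than $|Q|/d$, then $d+1$ of these
functions are positive multiples of the coordinates of a simplex.
\end{lemma}
\begin{proof}
By Farkas' lemma, the constant function $1$ is a nonnegative combination of
functions in the cover. By Carath\'eodory's theorem we can write
$1=\sum_j\lambda_j\phi_j$ with all $\lambda_j>0$ and the $\phi_j$ linearly
independent. These $\phi_j$ form a cover, so their weights sum to at least
$|Q|$, and there are at least $d+1$ of them. The functions $\lambda_j\phi_j$ are
therefore a basis of the space of affine functions. They sum to $1$, so they are
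the coordinates of a simplex.
\qed\end{proof}
Since $|Q|/d=\mu+\mu/d$, the lemma applies when all weights are at most $\mu+t$
for some $t<\mu/d$. For a cover of constant size the simplex can be found in
constant time.

The \emph{cones} of $S$ are the sets
$K_i=\{y\in\Rd:\psi_j(y)\leq0\text{ for all }j\neq i\}$, and its
\emph{clusters} are the sets $C_i=Q\cap K_i$. Note that
$C_i\subseteq Q(\psi_i)$ and that the clusters are disjoint. The remaining
points of $Q$ have at least two positive coordinates; we call them
\emph{outliers}.

\begin{lemma}\label{lem:cone}
Let $S$ be a simplex with slack at most $t$.
\begin{enumerate}
\item[(a)] There are at most $(d+1)t$ outliers, and every cluster has at least
$\mu-dt$ points.
\item[(b)] If $C_i\subseteq Q(\phi)$ and $w(\phi)\leq\mu+t$, then
$|Q(\phi)\setminus C_i|\leq(d+1)t$.
\item[(c)] If $\phi$ is positive at some point of $S$, then $\phi$ is positive
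on a whole cone of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum $\sum_i w(\psi_i)\leq|Q|+(d+1)t$ counts every point at least once and
every outlier at least twice. Also
$|C_i|\geq|Q|-\sum_{j\neq i}w(\psi_j)\geq\mu-dt$. This proves (a), and (b)
follows. For (c), choose $i$ so that $\phi(v_i)$ is largest. Then
$\phi(v_i)>0$, and every $y\in K_i$ satisfies
\[
\phi(y)=\phi(v_i)+\sum_{j\neq i}\psi_j(y)\bigl(\phi(v_j)-\phi(v_i)\bigr)
\geq\phi(v_i),
\]
because both factors in each term are nonpositive.
\qed\end{proof}

The next lemma shows that the clusters of one simplex of small slack also serve
for all other such simplices. We write $\sd$ for the symmetric difference.

\begin{lemma}\label{lem:rigid}
Let $S$ and $S'$ be simplices with slack at most $t<\mu/(2d+1)$. Suppose that
$\phi$ is positive at some point of $S'$ and $w(\phi)\leq\mu+t$. Then
$|Q(\phi)\sd C_i|\leq5(d+1)t$ for some cluster $C_i$ of $S$.
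\end{lemma}
\begin{proof}
We turn $S$ into $S'$ by exchanging one coordinate at a time. We maintain a
simplex $T$, initially $S$. Up to positive factors, each coordinate of $T$ is
either an \emph{old} one, inherited from $S$, or a \emph{new} one, taken from
$S'$. In particular $T$ has slack at most $t$.

Suppose that $T$ still has an old coordinate, and let $y$ be the corresponding
vertex of $T$. All new coordinates vanish at $y$. Some coordinate $\psi'$ of
$S'$ is positive at $y$, so $\psi'$ is not among the new coordinates. By
Lemma~\ref{lem:cone}(c), $\psi'$ is positive on a cone of $T$. Let $\psi$ be the
coordinate of $T$ that belongs to this cone. Both $Q(\psi)$ and $Q(\psi')$
contain the corresponding cluster of $T$, so
\begin{equation}\label{eq:share}
|Q(\psi)\cap Q(\psi')|\geq\mu-dt>(d+1)t .
\end{equation}
A point at which two different coordinates of $S'$ are positive is an outlier of
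$S'$, and there are at most $(d+1)t$ of those. Hence $\psi$ is old. We replace
$\psi$ by $\psi'$. The result is a cover, because $\psi'$ is positive on the
cone where all other coordinates of $T$ are nonpositive. By
Lemma~\ref{lem:cover} it defines a simplex, which is our next $T$.

After $d+1$ steps, every coordinate $\psi'$ of $S'$ has replaced a coordinate
$\psi$ of $S$ for which (\ref{eq:share}) holds. Both have weight at most
$\mu+t$, so $|Q(\psi)\sd Q(\psi')|\leq2(d+1)t$.

Now consider $\phi$. By Lemma~\ref{lem:cone}(c), $Q(\phi)$ contains a cluster of
$S'$. Let $\psi'$ be the coordinate of that cluster. By
Lemma~\ref{lem:cone}(b), $|Q(\phi)\sd Q(\psi')|\leq2(d+1)t$. If $\psi'$ replaced
$\psi_i$, then $|Q(\psi')\sd Q(\psi_i)|\leq2(d+1)t$, and
$|Q(\psi_i)\sd C_i|\leq(d+1)t$ by Lemma~\ref{lem:cone}(b). Adding the three
bounds proves the lemma.
\qed\end{proof}

\section{Exact Algorithms for Small Slack}
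\label{sec:exact}
A point $x$ has depth at least $\tau$ if and only if $\phi(x)\leq0$ for every
function $\phi$ of weight less than $\tau$. We solve this linear system without
listing its constraints. The expensive part of Chan's algorithm~\cite{C04} is to
test whether a candidate point violates a constraint. We choose the objective so
that every candidate lies in a simplex of small slack. By Lemma~\ref{lem:cone},
a violated constraint then consists of a cluster and a few more points, and such
constraints are easy to find.

We identify a function with its vector of $d+1$ coefficients. Every nonzero
function is a positive multiple of one on the boundary of the cross-polytope in
$\mathbb{R}^{d+1}$. This boundary consists of $2^{d+1}$ simplices of dimension
$d$. To avoid confusion, a closed simplex of dimension at most $d$ in the space
of functions is called a \emph{cell}. Each point $p$ defines a hyperplane
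$\{\phi:\phi(p)=0\}$ in this space.

We need two tools. The first is a form of linear programming with few violated
constraints~\cite{M95b,C96}. It is proved in Appendix~A.

\begin{lemma}\label{lem:few}
There is a constant $a\geq1$ with the following property. Suppose we are given a
cell $\Delta$, a set $X$ of $N\leq n$ points, a point $x$, and an integer
$0\leq q\leq n$. Then we can decide w.h.p.\ whether some $\phi\in\Delta$ has
$\phi(x)>0$ and $w_X(\phi)\leq q$, in $O(N\log z+\sqrt{N}z^a)$ time for
$z=(q+2)\log n$.
\end{lemma}

The second is Chan's lemma on LP-type problems~\cite{SW92} whose constraints are
given implicitly.

\begin{lemma}[\cite{C04}; see also \cite{CHJ22}]\label{lem:chan}
Consider an LP-type problem of constant combinatorial dimension, and suppose
that every input $I$ represents a set $f(I)$ of constraints. Assume that
\begin{enumerate}
\item[(i)] a basis for the constraints of $O(1)$ inputs of constant size can be
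found in $O(1)$ time;
\item[(ii)] an input $I$ of size $N$ can be split in time $D(N)$ into $O(1)$
inputs $I_j$ of size at most $\lceil N/2\rceil$ with $f(I)=\bigcup_jf(I_j)$;
\item[(iii)] for an input $I$ of size $N$ and a basis $B$, we can decide in time
$D(N)$ whether some constraint in $f(I)$ violates $B$.
\end{enumerate}
If $D(N)/N^{\eps}$ is nondecreasing for some constant $\eps>0$, then a basis of
$f(I)$ can be found in $O(D(N))$ expected time.
\end{lemma}

Our objective is defined by a simplex $S$ with coordinates $\psi_i$. Let
$g(x)=\max_i\psi_i(x)$. The sublevel sets of $g$ are compact. For a finite set
$B$ of functions, let $x(B)$ be the point that lexicographically minimizes
$(g(x),x_1,\ldots,x_d)$ subject to $\phi(x)\leq0$ for all $\phi\in B$. If no
point is feasible, that is, if $B$ is a cover, then $B$ has value $\infty$. This
is an LP-type problem of combinatorial dimension at most $d+1$. A function
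$\phi$ violates a feasible basis $B$ if and only if $\phi(x(B))>0$.

\begin{lemma}\label{lem:kkt}
Suppose that $\load(S)<|Q|/d$ and that $B$ is a feasible basis whose functions
have weight at most $\load(S)$. Then we can find in constant time a simplex
$S_B$ that contains $x(B)$ and has load at most $\load(S)$.
\end{lemma}
\begin{proof}
Let $x=x(B)$ and $s=g(x)$. The coordinates sum to $1$, so $s>0$. Call $\psi_i$
active if $\psi_i(x)=s$, and call $\phi\in B$ active if $\phi(x)=0$. The point
$x$ minimizes $g$ under the constraints. By linear programming duality there are
nonnegative multipliers on the active functions such that $\sum\lambda_i=1$ and
$\sum\lambda_i\psi_i+\sum\nu_{\phi}\phi$ has gradient zero. This function is
constant, and its value at $x$ is $s>0$. Hence the active functions form a
cover. Lemma~\ref{lem:cover} selects $d+1$ of them that define a simplex $S_B$.
All active functions are nonnegative at $x$, so $x\in S_B$.
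\qed\end{proof}

\begin{theorem}\label{thm:exact}
Let $Q$ be a set of at most $n$ points, let $S$ be a simplex with slack at most
$t<\mu_Q/d$, and let $z=(t+2)\log n$.
\begin{enumerate}
\item[(a)] Let $\tau\leq\load(S)$ be an integer. In
$O(|Q|\log z+|Q|^{1/2}z^a)$ expected time we can find, w.h.p., either a simplex
of load less than $\tau$, or a point $x$ of depth at least $\tau$ together with
a simplex that contains $x$ and has load at most $\load(S)$.
\item[(b)] With $O(\log(t+2))$ applications of (a) we can find a Tukey median
$x$ of $Q$ and a simplex $S'$ such that $x\in S'$ and $\load(S')=\dep(x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (a) we apply Lemma~\ref{lem:chan} to the functions of weight less than
$\tau$. An input is a triple $I=(\Delta,X,b)$, where $\Delta$ is a cell,
$X\subseteq Q$, and $b$ is an integer such that $w_Q(\phi)\leq b+w_X(\phi)$ for
all $\phi\in\Delta$. Its size is $|X|$, and it represents
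\[
f(I)=\{\phi\in\Delta: b+w_X(\phi)<\tau\}.
\]
The initial input is the union of the $2^{d+1}$ triples $(\Delta,Q,0)$, one for
each facet $\Delta$ of the cross-polytope. We split it and test it triple by
triple.

\emph{Condition (i).} The hyperplanes of $X$ divide $\Delta$ into faces. Suppose
that $\phi$ lies in the relative interior of a face and that $\phi'$ is a vertex
of this face. Then $w_X(\phi')\leq w_X(\phi)$. Moreover, $\phi$ is a convex
combination of these vertices. Hence $f(I)$ imposes the same constraints as the
finitely many vertices that belong to it. If $|X|=O(1)$, we list these vertices
in constant time.

\emph{Condition (ii).} Call $p\in X$ \emph{undecided} for a cell if $\phi(p)$
takes both positive and negative values on that cell. In $O(|X|)$ time we
compute a cutting of $\Delta$ into $O(1)$ cells, each with at most $|X|/2$
undecided points~\cite{Ch93}. A point that is undecided for a face of a cell is
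also undecided for the cell, so the same bound holds for all faces. For each
face $\Delta'$ of each cell, including the cell itself, we form an input
$(\Delta',X',b')$. Here $X'$ is the set of undecided points, and $b'-b$ is the
number of other points $p\in X$ such that $\phi(p)>0$ on the relative interior
of $\Delta'$. Then $b'+w_{X'}(\phi)\geq b+w_X(\phi)$ on $\Delta'$, with equality
on its relative interior. These relative interiors cover $\Delta$. Hence the new
triples are valid inputs, and their constraint sets have union $f(I)$.

\emph{Condition (iii).} Nothing violates an infeasible basis. Let $B$ be a
feasible basis and let $x=x(B)$. Lemma~\ref{lem:kkt} gives a simplex $S_B\ni x$
with slack at most $t$. Let $C_0,\ldots,C_d$ be its clusters. We compute the
sets $X\cap C_j$ in $O(|X|)$ time and put
\[
q_j=\min\bigl(\lfloor(d+1)t\rfloor,\ \tau-1-b-|X\cap C_j|\bigr).
\]
We claim that $f(I)$ contains a violated constraint if and only if, for some
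$j$, there is a $\phi\in\Delta$ with $\phi(x)>0$ and
$w_{X\setminus C_j}(\phi)\leq q_j$.

Such a $\phi$ has $b+w_X(\phi)\leq b+|X\cap C_j|+q_j<\tau$, so it belongs to
$f(I)$ and is violated. Conversely, let $\phi\in f(I)$ and $\phi(x)>0$. Then
$w_Q(\phi)<\tau\leq\mu+t$. By Lemma~\ref{lem:cone}, $Q(\phi)$ consists of a
cluster $C_j$ and at most $(d+1)t$ other points. Therefore
$w_{X\setminus C_j}(\phi)\leq(d+1)t$ and
$b+|X\cap C_j|+w_{X\setminus C_j}(\phi)=b+w_X(\phi)\leq\tau-1$. This proves the
claim. So the test reduces to one call of Lemma~\ref{lem:few} for each $j$ with
$q_j\geq0$.

All three conditions hold with $D(N)=O(N\log z+\sqrt Nz^a)$ and $\eps=1/2$, and
w.h.p.\ every test is answered correctly. Let $B$ be the final basis. If $B$ is
infeasible, then it is a cover with weights less than $\tau$, and
Lemma~\ref{lem:cover} gives a simplex of load less than $\tau$. Otherwise $x(B)$
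has depth at least $\tau$, and we return it together with $S_B$.

For (b), let $\tau^*$ be the largest depth. It lies between $\mu$ and
$\load(S)$. The first outcome of (a) implies $\tau^*<\tau$, and the second
implies $\tau^*\geq\tau$, so binary search finds $\tau^*$. If
$\load(S)>\tau^*$, a call with $\tau=\tau^*+1$ returns a simplex of load
$\tau^*$, and we replace $S$ by it. A last call with $\tau=\tau^*$ returns $x$
and $S'$.
\qed\end{proof}

\section{Centerpoints in $d$ Dimensions}
\label{sec:center}
It remains to find a simplex of small slack, or else a centerpoint. We first
approximate the largest depth with an error that is a power of $n$. We then show
that a simplex of slack $t$ lets us reduce the error to a power of $t$. From now
on $\mu=n/(d+1)$, and weights, depths, and loads refer to $P$ unless we say
otherwise. We fix a constant $\gamma>0$ that is small enough for both of the
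following lemmas. The first one is the usual approximation by
sampling~\cite{CEMST96}.

\begin{lemma}\label{lem:start}
In $O(n)$ time we can find a point $x$ and a cover $F$ of at most $d+1$
functions such that, w.h.p., $w(\phi)\leq\dep(x)+n^{1-\gamma}$ for all
$\phi\in F$.
\end{lemma}
\begin{proof}
Draw a sample $R$ of $s=\lceil n^{1/(2d+4)}\rceil$ independent uniform points
from $P$. There are $O(n^d)$ different sets $P(\phi)$. By Hoeffding's inequality
and a union bound, w.h.p.\ every $\phi$ satisfies
\[
|w_P(\phi)-(n/s)\,w_R(\phi)|=O\bigl(n\sqrt{(\log n)/s}\bigr)\leq n^{1-\gamma}/2,
\]
provided that $\gamma<1/(4d+8)$.

The hyperplanes of $R$ cut the boundary of the cross-polytope into faces with
$O(s^d)$ vertices in total. As in condition (i) above, $\dep_R(x)\geq\tau$ if
and only if $\phi(x)\leq0$ for all vertices $\phi$ with $w_R(\phi)<\tau$. We
solve this system for $\tau=1,\ldots,s+1$ by linear
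programming~\cite{Me84}, in $O(s^{d+1})=O(n)$ total time. Let $x$ be a solution
of the last feasible system, and let $F$ be an infeasible subsystem of the next
one with at most $d+1$ constraints. Then $w_R(\phi)\leq\dep_R(x)$ for all
$\phi\in F$. Passing from $R$ to $P$ costs at most $n^{1-\gamma}/2$ on each side
of this inequality.
\qed\end{proof}

Let $\beta=1/(2a+2)$, where $a$ is the constant of Lemma~\ref{lem:few}, and let
\[
t_{\min}=(\log n)^{2/\beta},\qquad t_{\max}=\mu/(6d+3).
\]

\begin{lemma}\label{lem:refine}
Suppose we are given a simplex $S$ with slack $t$, where
$t_{\min}\leq t\leq t_{\max}$. In $O(n)$ expected time we can find a point $x$
and a simplex $S'$ such that, w.h.p., $\load(S')\leq\dep(x)+t^{1-\gamma}$.
\end{lemma}
\begin{proof}
Let $u=t^{\beta}$ and $\theta=u/t$. Note that $u\geq\log^2n$. We split $P$ into
$d+2$ strata: the clusters $C_0,\ldots,C_d$ of $S$ and the set of outliers. From
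each stratum $Z$ we draw $\lceil\theta|Z|\rceil$ independent uniform points. Let
$R$ be the whole sample, and let $R_i$ be the part drawn from $C_i$. The sets
$R_i$ are the clusters of $S$ with respect to $R$, and
$\theta n\leq|R|\leq\theta n+d+2$.

\emph{Accuracy of the sample.} Let $A$ be a set of the form $Z\cap P(\phi)$ or
$Z\setminus P(\phi)$. The number of sample points in $A$ is binomial, with mean
between $\theta|A|$ and $\theta|A|+1$. There are $O(n^d)$ such sets. By
Bernstein's inequality, w.h.p.\ each of these numbers differs from $\theta|A|$
by $O(\sqrt{\theta|A|\log n}+\log n)$.

For a function $\phi$ and an index $i$, put
\[
\sigma=\theta\,|P(\phi)\sd C_i|,\qquad \sigma_R=|R(\phi)\sd R_i|.
\]
The set $P(\phi)\sd C_i$ is a disjoint union of $d+2$ sets $A$ as above, namely
$C_i\setminus P(\phi)$ and the sets $Z\cap P(\phi)$ for $Z\neq C_i$. The weight
$w_P(\phi)$ equals $|C_i|$ minus the size of the first set plus the sizes of the
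others. The same holds in $R$, and $|R_i|$ differs from $\theta|C_i|$ by at most
$1$. Hence both $|\sigma_R-\sigma|$ and $|w_R(\phi)-\theta w_P(\phi)|$ are
$O(\sqrt{\sigma\log n}+\log n)$. The first of these bounds gives
$\sigma=O(\sigma_R+\log n)$. Consequently there is an $E=O(\sqrt{u\log n})$ such
that, for all $\phi$ and $i$,
\begin{equation}\label{eq:sample}
\min(\sigma,\sigma_R)\leq10(d+1)u
\quad\Longrightarrow\quad |w_R(\phi)-\theta w_P(\phi)|\leq E .
\end{equation}
Since $u\geq\log^2n$, we have $E\leq u/2$.

\emph{Solving the sample.} By Lemma~\ref{lem:cone}(b), every coordinate $\psi_i$
of $S$ has $\sigma\leq(d+1)u$. So (\ref{eq:sample}) gives
\[
\load_R(S)\leq\theta(\mu+t)+E\leq\mu_R+2u .
\]
The bound $t\leq t_{\max}$ implies $2t<\mu/(2d+1)$ and $2u<\mu_R/(2d+1)$. Thus
Theorem~\ref{thm:exact}(b) applies to $R$. It returns a simplex $S'$ and a point
$x\in S'$ with $\load_R(S')=\dep_R(x)$. Call this common value $\tau$. Since no
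depth exceeds the load of a simplex,
\begin{equation}\label{eq:tau}
\tau\leq\load_R(S)\leq\theta(\mu+t)+E .
\end{equation}

\emph{The load of $S'$.} With respect to $R$, both $S$ and $S'$ have slack at
most $2u$. Apply Lemma~\ref{lem:rigid} in $R$ to a coordinate of $S'$. It gives
$\sigma_R\leq10(d+1)u$ for some $i$. By (\ref{eq:sample}) and (\ref{eq:tau}),
\begin{equation}\label{eq:load}
\load_P(S')\leq(\tau+E)/\theta\leq\mu+t+2E/\theta\leq\mu+2t .
\end{equation}

\emph{The depth of $x$.} By (\ref{eq:load}), both simplices have slack at most
$2t$ with respect to $P$. Let $\phi(x)>0$. If $w_P(\phi)\leq\mu+2t$, then
Lemma~\ref{lem:rigid} in $P$ gives $\sigma\leq10(d+1)u$ for some $i$. By
(\ref{eq:sample}), $\theta w_P(\phi)\geq w_R(\phi)-E\geq\tau-E$. If
$w_P(\phi)>\mu+2t$, then $\theta w_P(\phi)\geq\tau-E$ follows from
(\ref{eq:tau}). Hence $\dep_P(x)\geq(\tau-E)/\theta$. Together with
(\ref{eq:load}) this yields
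\[
\load_P(S')-\dep_P(x)\leq 2E/\theta=O\bigl(t\sqrt{(\log n)/u}\bigr)
=O(t^{1-\beta/4}),
\]
which is at most $t^{1-\gamma}$ if $\gamma\leq\beta/5$.

\emph{Running time.} The strata and the sample are computed in $O(n)$ time. We
apply Theorem~\ref{thm:exact} with $|R|=O(nu/t)$ and $z=O(u^{3/2})$. This takes
$O(|R|z^a\log u)=O((n/t)u^{2+2a})=O(n)$ expected time.
\qed\end{proof}

\begin{theorem}\label{thm:center}
For every fixed $d$ there is an algorithm that, given $n$ points in $\Rd$, runs
in $O(n\log\log n)$ expected time and returns a centerpoint with probability at
least $1-1/n$.
\end{theorem}
\begin{proof}
The algorithm has three stages. We first analyze it under the assumption that
all high-probability events occur.

\emph{Stage 1.} We apply Lemma~\ref{lem:start} and compute the largest weight in
$F$. If it exceeds $\mu+t_{\max}$, we output $x$. In this case
$\dep(x)\geq\mu+t_{\max}-n^{1-\gamma}\geq\mu+t_{\max}/2$. Otherwise
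Lemma~\ref{lem:cover} turns $F$ into a simplex $S$ with slack at most
$t_{\max}$.

\emph{Stage 2.} While the slack $t$ of $S$ is at least $t_{\min}$, we apply
Lemma~\ref{lem:refine} and compute the slack $t'$ of $S'$ in $O(n)$ time. If
$t'\geq t/2$, we output $x$. In this case
\begin{equation}\label{eq:stop}
\dep(x)\geq\mu+t'-t^{1-\gamma}\geq\mu+t/4 .
\end{equation}
If $t'<t/2$, we replace $S$ by $S'$ and continue.

\emph{Stage 3.} Now $S$ has slack less than $t_{\min}$. We apply
Theorem~\ref{thm:exact}(a) to $P$ with $\tau=\lceil\mu\rceil$. No simplex has
load less than $\tau$, so the result is a point of depth at least $\tau$. We
output it.

In every case the output is a centerpoint. Stage 1 takes $O(n)$ time. Stage 3
takes $O(n\log\log n)$ expected time, because $z=\log^{O(1)}n$ there. To count
the rounds of Stage 2, let $k$ be the excess of $P$. In every round
\[
k\leq t'\leq\dep(x)-\mu+t^{1-\gamma}\leq k+t^{1-\gamma}.
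\]
If $k\geq t^{1-\gamma}$, then $t'\leq2k$. The following round, if there is one,
produces a slack of at least $k\geq t'/2$ and is therefore the last. If
$k<t^{1-\gamma}$, then $t'\leq2t^{1-\gamma}\leq t^{1-\gamma/2}$, which can
happen only $O(\log\log n)$ times. So Stage 2 has $O(\log\log n)$ rounds, each
taking $O(n)$ expected time.

To account for failures, we abort the computation after $n^3$ steps, or as soon
as some step cannot be carried out. At most $n^3$ high-probability events are
involved, and we let each of them fail with probability at most $n^{-7}$. Runs
in which one fails then have total probability at most $n^{-4}$ and add $O(1)$
to the expected time. By Markov's inequality, the probability that the time
limit is reached without such a failure is $O((\log\log n)/n^2)$.
\qed\end{proof}

\subsection{Approximate and Exact Tukey Medians}
\label{sec:median}
The algorithm stops before Stage 3 only when it has found a point that is almost
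as deep as possible. It therefore also approximates the Tukey median, with an
error that depends only on the excess.

\begin{theorem}\label{thm:median}
For every fixed $d$ there is a constant $\rho<1$ such that the following holds
for every set of $n$ points in $\Rd$ whose largest depth is $n/(d+1)+k$. Each of
the two algorithms succeeds with probability at least $1-1/n$.
\begin{enumerate}
\item[(a)] A centerpoint of depth at least $n/(d+1)+k-k^{\rho}$ can be found in
$O(n(\log\log n)^2)$ expected time.
\item[(b)] A Tukey median can be found in $O(n\log^2(k+\log n)+k^{O(1)})$
expected time.
\end{enumerate}
\end{theorem}
\begin{proof}
We run the algorithm of Theorem~\ref{thm:center}, but in Stage 3 we use
Theorem~\ref{thm:exact}(b). That stage now returns a Tukey median in
$O(n(\log\log n)^2)$ expected time, which suffices for both parts.

If the algorithm stops in Stage 1, then $k\geq t_{\max}/2=\Omega(n)$. No depth
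exceeds the largest weight in $F$, so $\dep(x)\geq\mu+k-n^{1-\gamma}$. If it
stops in Stage 2, then $k\geq t/4$ by (\ref{eq:stop}), and
$\dep(x)\geq\load(S')-t^{1-\gamma}\geq\mu+k-t^{1-\gamma}$. In both cases the
error is $O(k^{1-\gamma})$ and $k\geq t_{\min}/4$. This proves (a) with
$\rho=1-\gamma/2$.

For (b) we do not stop at these two places. In the first case we solve the
linear systems from the proof of Lemma~\ref{lem:start} for $P$ itself, in
$O(n^{d+1})=k^{O(1)}$ time. In the second case $S$ has slack $t\leq4k$, and we
apply Theorem~\ref{thm:exact}(b) to $P$. With $z=O(k\log n)$ and
$\sqrt n\,z^a\leq n+z^{2a}$, the expected time is
$O(n\log^2(k+\log n)+k^{O(1)})$. Failures are handled as before, with a larger
polynomial time limit.
\qed\end{proof}

\section*{Appendix A. Proof of Lemma~\ref{lem:few}}
We guess the violated constraints by sampling. We then solve all the resulting
linear programs together by Clarkson's method~\cite{Cl95}, as in Chan's
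treatment of batched queries~\cite{C96}.

For $Y\subseteq X$, consider the functions $\phi\in\Delta$ that are nonpositive
on $Y$. If there are any, let $\phi_Y$ be the one that maximizes $\phi(x)$, with
ties broken lexicographically. This is a linear program with at most $d$
variables, so it can be solved in $O(|Y|+1)$ time~\cite{Me84}.

Suppose that a solution $\phi$ exists. Let $V=X(\phi)$ and
$\phi^*=\phi_{X\setminus V}$. Then $\phi^*(x)\geq\phi(x)>0$ and
$X(\phi^*)\subseteq V$, so $\phi^*$ is a solution too. There is a set
$B\subseteq X\setminus V$ of at most $d$ points with $\phi_B=\phi^*$. Call $Y$
\emph{good} if $B\subseteq Y\subseteq X\setminus V$. A set that contains each
point independently with probability $1/(q+2)$ is good with probability at least
$(q+2)^{-d}/e$. We use $M=O((q+2)^d\log n)$ independent sets $Y_1,\ldots,Y_M$ of
this kind, so that w.h.p.\ one of them is good. The membership of a point in
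these sets is drawn only when it is first needed.

We maintain a set $W\subseteq X$. Initially $W=W_0$, where $W_0$ contains each
point independently with probability $N^{-1/2}$. We perform $d+1$ rounds. In
each round we compute $\phi_j=\phi_{Y_j\cap W}$ for every $j$ for which it
exists. We then add to $W$ all points of $X$ at which some $\phi_j$ is positive.
After the last round, $W$ contains $X(\phi_j)$ for every $j$, so we can compute
the weights $w_X(\phi_j)$ from $W$. We accept if some $\phi_j$ has
$\phi_j(x)>0$ and $w_X(\phi_j)\leq q$.

The algorithm accepts only if a solution exists. Conversely, let $Y_j$ be good.
Then $\phi^*$ is feasible for $Y_j\cap W$ in every round. If
$\phi_j\neq\phi^*$, then $\phi_j$ is better than $\phi_B$, so it is positive at
a point of $B$. This point lies in $Y_j$ and hence was not yet in $W$, and it is
added now. This can happen at most $d$ times, and once $\phi_j=\phi^*$ it stays
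so as $W$ grows. Therefore $\phi_j=\phi^*$ in the last round, and the algorithm
accepts.

It remains to bound the time. The set $Y_j\cap W_0$ contains each point
independently with probability $1/((q+2)\sqrt N)$. There are $O(N^d)$ different
sets $X(\phi)$. By a union bound, w.h.p.\ every function that is nonpositive on
some $Y_j\cap W_0$ has $w_X(\phi)=O(z\sqrt N)$. This applies to every $\phi_j$
in every round. Also $|W_0|=O(\sqrt N+\log n)$ w.h.p. Hence
$|W|=O(Mz\sqrt N)$, and we abort if this bound is exceeded. Drawing the
memberships, solving the linear programs, and computing the weights take
$O(M|W|)$ time.

To find the points that must be added to $W$, we build a point location
structure for the at most $M$ hyperplanes $\{y\in\Rd:\phi_j(y)=0\}$. This takes
$M^{O(1)}$ time, and afterwards we can decide in $O(\log M)$ time whether some
$\phi_j$ is positive at a given point~\cite{DL76}. Since $M=z^{O(1)}$, the total
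time is $O(N\log z)+\sqrt N\,z^{O(1)}$.
\qed

\end{document}
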